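\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathrsfs,times,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{{\rm e}}
\newcommand{\de}{{\rm d}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\dv}{{\rm div}}
\newcommand{\res}{\mathop{\hbox{\vrule height 7pt width .5pt depth 0pt
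\vrule height .5pt width 6pt depth 0pt}}\nolimits}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Critical fractional multi-phase transitions]{Critical fractional multi-phase transitions\\ and quantized minimal interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\section{Introduction}

A mixture of several immiscible phases in a bounded open set $\Om\subset\R^n$, $n\geq2$, is classically modelled by the Allen-Cahn energy
$$\int_\Om \eps|\nabla u|^2+\frac1\eps W(u)\,\de x\,,$$
where $u:\Om\to\R^d$ and the potential $W\geq0$ vanishes on a finite set $\cZ=\{\ba_1,\ldots,\ba_m\}$. As $\eps\to0$, minimizers converge to partitions of least weighted area \cite{Mod,Bal}. For general critical points, the reference result is the theorem of Hutchinson and Tonegawa \cite{HT}. It states that, in the scalar two-phase case, the energy concentrates on a stationary varifold whose density is an integer multiple of the energy of one layer. The proof depends on a pointwise gradient bound which is not available for systems. Bethuel \cite{Bet} has obtained rectifiability and a form of stationarity for systems in the plane, and Laux and Takasao \cite{LT} have treated the parabolic problem for suitable potentials and well-prepared data.

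When the Laplacian is replaced by $(-\Delta)^s$, the limit depends on the position of $s$ with respect to $1/2$, see \cite{SV}. For $s<1/2$, scalar critical points converge to stationary nonlocal minimal surfaces \cite{MSW}, whose regularity is studied in \cite{WWW,WW}. Gabard and Millot \cite{GM} have extended this convergence to arbitrary multiple-well systems. Their limits are stationary nonlocal partitions with surface tensions
$$\sigma_{ij}:=|\ba_i-\ba_j|^2\,.$$
The energy converges without loss in that regime, and no multiplicity appears.

This article deals with the critical exponent $s=1/2$, that is with the system
\begin{equation}\label{eq}
(-\Delta)^{1/2}u+\frac1\eps\nabla W(u)=0\quad\text{in }\Om\,,\qquad u:\R^n\to\R^d\,.
\end{equation}
Its energy is
$$\mathcal{E}_\eps(u,\Om):=\frac{\gamma_n}{4}\iint_{(\R^n\times\R^n)\setminus(\Om^c\times\Om^c)}\frac{|u(x)-u(y)|^2}{|x-y|^{n+1}}\,\de x\,\de y+\frac1\eps\int_\Om W(u)\,\de x\,,$$
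with $\gamma_n:=\pi^{-\frac{n+1}{2}}\Gamma(\frac{n+1}{2})$. Energies of this type describe boundary phase transitions and dislocations of Peierls-Nabarro type. After division by $|\log\eps|$, their $\Gamma$-limits are local interfacial energies: see \cite{ABS,SV,GaM} for scalar models, and \cite{CGM} for vector valued ones, where the limit is the relaxation of a tension which is quadratic in the jump. Concerning critical points, Kumar \cite{Kum} associates a stationary rectifiable varifold with the scalar double-well equation. We know of no such result for systems.

Our objective is to prove the full analogue of the Hutchinson-Tonegawa theorem for \eqref{eq}, including the quantization of the density, in every dimension and for any number of phases. We make the following assumptions on the potential.
\begin{enumerate}
\item[(H1)] $W\in C^2(\R^d;[0,\infty))$.
\item[(H2)] The set $\cZ=\{W=0\}$ consists of $m\geq2$ points, and $D^2W$ is positive definite at each of them.
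\end{enumerate}
We consider $\eps_k\to0$ and distributional solutions $u_k$ of \eqref{eq}, with $\eps=\eps_k$, such that
\begin{equation}\label{bounds}
\sup_k\|u_k\|_{L^\infty(\R^n)}<\infty\quad\text{and}\quad\sup_k\frac{\mathcal{E}_{\eps_k}(u_k,\Om)}{|\log\eps_k|}<\infty\,.
\end{equation}
No minimality, stability or exterior condition is imposed. The normalized energy measures on $\Om$ are
$$\mu_k:=\frac{1}{|\log\eps_k|}\Big(\frac{\gamma_n}{4}\int_{\R^n}\frac{|u_k(x)-u_k(y)|^2}{|x-y|^{n+1}}\,\de y+\frac{1}{\eps_k}W(u_k(x))\Big)\,\de x\,.$$
The first result says that the limiting interface is minimal, whatever the potential.

\begin{theorem}\label{main1}
Assume {\rm (H1)-(H2)} and \eqref{bounds}. There exist a subsequence, a relatively closed and countably $(n-1)$-rectifiable set $\Sigma\subset\Om$, a function $\theta:\Sigma\to(0,\infty)$ bounded away from zero, and a map $u_*\in BV_{\rm loc}(\Om;\cZ)$ such that
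\begin{itemize}[leftmargin=25pt]
\item[\rm (i)] $\mu_k\rightharpoonup\mu:=\theta\,\cH^{n-1}\res\Sigma$, and the varifold defined by $(\Sigma,\theta)$ is stationary in $\Om$;
\item[\rm (ii)] for every small $\varrho>0$, the sets $\{\dist(u_k,\cZ)\geq\varrho\}$ converge to $\Sigma$ locally uniformly in $\Om$;
\item[\rm (iii)] $u_*$ is locally constant in $\Om\setminus\Sigma$, and $\|u_k-u_*\|_{L^\infty(K)}\leq C_K\eps_k$ for every compact set $K\subset\Om\setminus\Sigma$;
\item[\rm (iv)] $\int_KW(u_k)\,\de x\leq C_K\eps_k$ for every compact set $K\subset\Om$.
\end{itemize}
\end{theorem}

Our main result identifies the density. A {\sl chain} from $\ba\in\cZ$ to $\ba'\in\cZ$ is a finite sequence $\ba=\ba_{j_0},\ba_{j_1},\ldots,\ba_{j_\kappa}=\ba'$ with $\kappa\geq1$ and $j_{i-1}\neq j_i$. Its {\sl cost} is $\sigma_{j_0j_1}+\cdots+\sigma_{j_{\kappa-1}j_\kappa}$. We denote by $u_*^\pm$ the traces of $u_*$ on the two sides of $\Sigma$. They may coincide.

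\begin{theorem}\label{main2}
In the setting of Theorem \ref{main1}, the following holds for $\cH^{n-1}$-a.e. $x\in\Sigma$.
\begin{itemize}[leftmargin=25pt]
\item[\rm (i)] $2\pi\theta(x)$ is at least the smallest cost of a chain from $u_*^-(x)$ to $u_*^+(x)$.
\item[\rm (ii)] If the triangle inequality
\begin{equation}\label{TI}
\sigma_{ij}\leq\sigma_{il}+\sigma_{lj}\qquad\forall i,j,l\in\{1,\ldots,m\}
\end{equation}
holds, then $2\pi\theta(x)$ is equal to the cost of a chain from $u_*^-(x)$ to $u_*^+(x)$.
\end{itemize}
\end{theorem}

Condition \eqref{TI} means that no three wells form an angle larger than $\pi/2$. It involves only the position of the wells, and not the shape of $W$. In particular, if $\sigma_{ij}=\sigma$ for all $i\neq j$, then $\frac{2\pi}{\sigma}\mu$ is the weight of a {\sl stationary integral varifold}. This covers every potential whose wells are the vertices of a regular simplex, the case $m=2$ being the simplest one.

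Theorem \ref{main1} does not need the triangle inequality, but quantization does. Our last result exhibits a continuum of densities.

\begin{theorem}\label{main3}
Let $\cZ=\{(\pm\alpha,0,0),(0,\pm\beta,\gamma)\}\subset\R^3$ with $\alpha,\beta>0$, $\gamma\geq0$ and $\alpha^2>\beta^2+\gamma^2$, and let $W(y)=\prod_{\ba\in\cZ}|y-\ba|^2$. For every $n\geq2$ and every $\vartheta$ such that
$$\alpha^2+\beta^2+\gamma^2<\pi\vartheta<2\alpha^2\,,$$
there exist $\eps_k\to0$ and solutions $u_k$ of \eqref{eq} in $\R^n$, satisfying \eqref{bounds} in every disc, such that $\mu_k\rightharpoonup\vartheta\,\cH^{n-1}\res\{x_n\in\mathbb{Z}\}$.
\end{theorem}

For four wells of this form, \eqref{TI} is equivalent to $|\alpha^2-\beta^2|\leq\gamma^2$, and an isometry exchanges the roles of $\alpha$ and $\beta$. Within this family of potentials, quantization therefore holds if and only if \eqref{TI} does. We do not claim that it fails for every potential violating \eqref{TI}.

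These results should be compared with the complex Ginzburg-Landau equation, which has the same logarithmic scaling. There the energy concentrates on a stationary rectifiable varifold of codimension two \cite{LR,BBO}, and it is quantized in the plane \cite{CM}. In higher dimensions, Pigati and Stern \cite{PS} have shown that quantization holds below density two and fails above. Our proof of Theorem \ref{main1} adapts the clearing-out method of \cite{LR,BBO}, the potential estimate of \cite{BBM}, and the stress tensor argument of \cite{AS}. Theorem \ref{main3} is analogous to the examples of \cite{PS}, although the construction is different. By contrast, Theorem \ref{main2} gives quantization at all densities.

Let us describe its proof. Near a typical point of $\Sigma$, a typical normal line crosses finitely many layers, at positions $h_i$ and with jumps $\bb_i$. The energy on this line is approximately
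$$\frac1{2\pi}\sum_{i,j}\bb_i\cdot\bb_j\,\log\frac{1}{|h_i-h_j|+\eps}\,.$$
Layers at a distance $\eps^\tau$, with $0<\tau<1$, can thus produce a density which depends continuously on $\tau$. Under \eqref{TI}, their interaction only lowers the energy, so that $2\pi\theta\leq\sum_i|\bb_i|^2$. The main point is that the opposite inequality holds on average, for every potential. We prove it by comparing both sides with the quantity
\begin{equation}\label{virialintro}
\frac1\eps\int W(u)\,\de x+\int_{\{z<L\eps\}}|\nabla'u^\e|^2\,\de x\,\de z\,,
\end{equation}
where $u^\e$ is the harmonic extension of $u$, $\nabla'$ is the gradient in the directions tangent to $\Sigma$, and $L$ is a large constant. The monotonicity formula, averaged over centers and scales, bounds \eqref{virialintro} from above by $\theta$ per unit area. A Pohozaev identity for the Hopf differential in the normal planes, in the spirit of \cite{BBH,CM}, bounds it from below by the average of $\frac1{2\pi}\sum_i|\bb_i|^2$. The second term in \eqref{virialintro} accounts for possible oscillations of the layers at scale $\eps$. Thanks to it, we never have to show that the layers are one-dimensional.

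Section \ref{prelim} collects the basic estimates. The clearing-out property is established in Section \ref{secclear}, and Theorem \ref{main1} is proved in Section \ref{secasymp}. Section \ref{secflat} describes solutions near a point of $\Sigma$ having a tangent plane. Theorems \ref{main2} and \ref{main3} are proved in Sections \ref{secquant} and \ref{secfail}.

\subsection*{Notation}
Points of $\R^{n+1}_+=\R^n\times(0,\infty)$ are written $\mathbf{x}=(x,z)$, and $\R^n$ is identified with $\{z=0\}$. We write $B_r(x)$, $D_r(x)$ and $D'_r(x')$ for open balls in $\R^{n+1}$, $\R^n$ and $\R^{n-1}$, and $\omega_{n-1}:=|D_1'|$. We set $\lambda:=|\log\eps|$ and $\lambda_k:=|\log\eps_k|$. Sets $A_k$ converge locally uniformly in $\Om$ to $A$ if, for every compact $K\subset\Om$ and $r>0$, each of $A_k\cap K$ and $A\cap K$ lies in the $r$-neighborhood of $A$ and $A_k$ respectively, for $k$ large. All solutions satisfy $\|u\|_{L^\infty(\R^n)}\leq b$ for a fixed number $b$. Unless otherwise stated, the constants $c$ and $C$ depend only on $n$, $d$, $W$ and $b$.

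\section{Preliminaries}\label{prelim}

\subsection{The harmonic extension}
For a bounded map $f$ on $\R^n$, let $f^\e$ be its convolution with the Poisson kernel $\mathbf{P}(x,z)=\gamma_nz(|x|^2+z^2)^{-\frac{n+1}2}$. Since $|\nabla\mathbf{P}|\leq C(|x|+z)^{-n-1}$, we have for $r\geq0$
\begin{equation}\label{far}
|\nabla f^\e(x,z)|\leq\frac{C\|f\|_{L^\infty}}{r+z}\quad\text{if }f=0\text{ in }D_r(x)\,.
\end{equation}
If $f$ is Lipschitz and compactly supported, Plancherel's theorem gives
\begin{gather}
\int_{\R^{n+1}_+}|\nabla f^\e|^2\,\de\mathbf{x}=c_n\iint\frac{\nabla f(x)\cdot\nabla f(y)}{|x-y|^{n-1}}\,\de x\,\de y\leq\|f\|_{L^2}\|\nabla f\|_{L^2}\,,\label{planch1}\\
\int_{\R^n}|\nabla f^\e(x,z)|^2\,\de x=2\int_{\R^n}|\nabla_xf^\e(x,z)|^2\,\de x\leq C\min\big\{\|\nabla f\|^2_{L^2},z^{-2}\|f\|_{L^2}^2\big\}\,.\label{planch2}
\end{gather}
Formula \eqref{planch2} also holds in dimension one.

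\subsection{Boundary reactions and the monotonicity formula}
In the rest of this section and in the next one, $u$ solves \eqref{eq} and $v:=u^\e$. Then $v$ is harmonic and $\partial_zv=\eps^{-1}\nabla W(u)$ on $\Om$. By the H\"older and Schauder estimates for the Neumann problem, applied to each component as in \cite[Section 2]{CSM}, the map $v$ is of class $C^1$ up to $\Om$ and
\begin{equation}\label{lip}
|\nabla v(x,z)|\leq\frac{C}{\eps+z}\quad\text{if }D_\eps(x)\subset\Om\,.
\end{equation}
We consider the measure
$$\bE:=\tfrac12|\nabla v|^2\,\de\mathbf{x}+\eps^{-1}W(u)\,\de x\quad\text{on }\Om\times[0,\infty)\,,$$
the second term being carried by $\{z=0\}$. Let $\mathbf{X}=(X,\mathbf{X}_{n+1})$ be a $C^1$ vector field with compact support in $\Om\times[0,\infty)$ and with $\mathbf{X}_{n+1}=0$ on $\Om$. Multiplying $\Delta v=0$ by $\mathbf{X}\cdot\nabla v$ gives
\begin{equation}\label{stat}
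\int\Big(\frac12|\nabla v|^2\dv\mathbf{X}-\sum_{i,j=1}^{n+1}(\partial_iv\cdot\partial_jv)\,\partial_j\mathbf{X}_i\Big)\de\mathbf{x}+\frac1\eps\int W(u)\,\dv_xX\,\de x=0\,.
\end{equation}

We fix a smooth nonincreasing function $\varphi$ on $[0,\infty)$, constant on $[0,1/2]$, vanishing on $[1,\infty)$, and such that $\int_{\R^{n-1}}\varphi(|y'|)\,\de y'=1$. For $\overline D_r(x)\subset\Om$ we set
$$\Theta(x,r):=\frac1{r^{n-1}}\int\varphi\Big(\frac{|\mathbf{y}-x|}{r}\Big)\de\bE(\mathbf{y})\,,\qquad\bw(x,r):=\frac1{\eps r^{n-1}}\int_{D_r(x)}W(u)\,\de y\,.$$
Thus $c\,\bE(B_{r/2}(x))\leq r^{n-1}\Theta(x,r)\leq C\,\bE(B_r(x))$. Let $\Psi(\mathbf{y}):=-\varphi'(|\mathbf{y}|)\,\mathbf{y}\otimes\mathbf{y}/|\mathbf{y}|$, a smooth field of nonnegative matrices. The choice $\mathbf{X}=\varphi(|\mathbf{y}-x|/r)(\mathbf{y}-x)$ in \eqref{stat} yields the {\sl monotonicity formula}
\begin{equation}\label{mono}
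r\partial_r\Theta(x,r)=\frac1{r^{n-1}}\int\varphi\Big(\frac{|y-x|}{r}\Big)\frac{W(u)}{\eps}\,\de y+\frac1{r^{n-1}}\int\Psi\Big(\frac{\mathbf{y}-x}{r}\Big)[\nabla v,\nabla v]\,\de\mathbf{y}\,.
\end{equation}
In particular,
\begin{equation}\label{mono2}
r\partial_r\Theta(x,r)\geq c\,\bw(x,r/2)\,.
\end{equation}

\subsection{The transition set}
We fix $\varrho>0$ so small that the balls $\{|y-\ba_j|\leq2\varrho\}$ are disjoint and that $D^2W$ is uniformly positive definite on them. Constants may depend on this choice. The {\sl transition set} is
$$\cT:=\{x\in\Om:\dist(u(x),\cZ)\geq\varrho\}\,.$$
We also fix a smooth map $\Pi:\R^d\to\R^d$ equal to $\ba_j$ on $\{|y-\ba_j|\leq\varrho\}$ for each $j$. By (H2) and \eqref{lip}, at distance at least $\eps$ from $\partial\Om$ we have
\begin{equation}\label{Pi}
|u-\Pi(u)|^2+|\nabla W(u)|^2\leq CW(u)\,,\qquad|\nabla(\Pi(u))|\leq\frac C\eps\mathbf{1}_{\cT}\leq\frac C\eps W(u)\,.
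\end{equation}

\begin{lemma}\label{decay}
If $r\geq\eps$ and $D_r(x_0)\subset\Om\setminus\cT$, there is $\ba\in\cZ$ such that $|u-\ba|\leq C\eps/r$ in $D_{3r/4}(x_0)$. Moreover $|\nabla v(x_0,z)|\leq C/(r+z)$ for all $z>0$.
\end{lemma}

\begin{proof}
By connectedness, $|u-\ba|<\varrho$ in $D_r(x_0)$ for one well $\ba$. Let $\psi\geq0$ be smooth and bounded, with $\psi=0$ in $D_{3r/4}(x_0)$, $\psi\geq b+|\ba|$ outside $D_{7r/8}(x_0)$, and $|(-\Delta)^{1/2}\psi|\leq C/r$. Suppose that $|u-\ba|-\psi$ has a positive supremum. It is attained at a point $\bar x\in D_r(x_0)$. If $\xi$ is the direction of $u(\bar x)-\ba$, then $\xi\cdot(u-\ba)-\psi$ is also maximal at $\bar x$, so that
$$0\leq(-\Delta)^{1/2}(\xi\cdot u-\psi)(\bar x)\leq-\frac c\eps|u(\bar x)-\ba|+\frac Cr\,.$$
Hence $|u-\ba|-\psi\leq C\eps/r$, which is the first claim. The Poisson formula then gives $|v-\ba|\leq C(\eps+z)/r$ above $D_{r/2}(x_0)$. The gradient bound follows from interior estimates if $z\geq\eps/8$. If $z<\eps/8$, it follows from the boundary estimates at scale $\eps$, since $\nabla W$ is Lipschitz and vanishes at $\ba$.
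\end{proof}

\begin{lemma}\label{heights}
Let $r\geq\eps$. If $D_{3r}(x_0)\subset\Om$, then
\begin{equation}\label{rellich}
\eps\int_{D_r(x_0)}|\nabla u|^2\,\de x\leq Cr^{n-1}\big(1+\bw(x_0,2r)\big)\,.
\end{equation}
If $D_{6r}(x_0)\subset\Om$, then for every $z>0$,
\begin{equation}\label{height}
\int_{D_r(x_0)}|\nabla v(x,z)|^2\,\de x\leq\frac{Cr^{n-1}}{\eps+z}\big(1+\bw(x_0,4r)\big)\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be a cut-off function supported in $D_{2r}(x_0)$, equal to $1$ in $D_{3r/2}(x_0)$, with $|\nabla\chi|\leq C/r$. We multiply the identity $\partial_z(|\nabla_xv|^2-|\partial_zv|^2)=2\,\dv_x(\partial_zv\cdot\nabla_xv)$ by $\chi$ and integrate over $\R^{n+1}_+$. By \eqref{lip},
$$\int\chi|\nabla u|^2\,\de x\leq\frac1{\eps^2}\int\chi|\nabla W(u)|^2\,\de x+\frac{Cr^{n-1}}{\eps}\,,$$
and \eqref{rellich} follows from \eqref{Pi}.

Next write $u=f+g+(1-\chi)u$ with $f:=\chi\Pi(u)$ and $g:=\chi(u-\Pi(u))$, and set $A:=r^{n-1}(1+\bw(x_0,4r))$. By \eqref{Pi} and \eqref{rellich}, we have $\|\nabla f\|_{L^1}\leq CA$, $\|g\|_{L^2}^2\leq C\eps A$ and $\|\nabla g\|_{L^2}^2\leq CA/\eps$. Moreover $|\nabla_xf^\e|\leq C/(\eps+z)$ and $\|\nabla_xf^\e(\cdot,z)\|_{L^1}\leq\|\nabla f\|_{L^1}$. Hence \eqref{height} follows from \eqref{planch2} for $f$ and $g$, and from \eqref{far} for $(1-\chi)u$.
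\end{proof}

\section{The clearing-out property and the potential energy}\label{secclear}

\begin{proposition}[\bf Clearing-out]\label{clear}
There is $\eta_0>0$ such that, if $p\in\cT$, $r\geq\eps$ and $D_{2r}(p)\subset\Om$, then
$$\Theta(p,r)\geq\eta_0\big(1+\log(r/\eps)\big)\,.$$
\end{proposition}

\begin{proof}
By \eqref{lip}, $W(u)\geq c$ in $D_{c\eps}(p)$, so that $\Theta(p,\eps)\geq c_0>0$. It is therefore enough to find $\Lambda\geq4$ and $\eta\in(0,1)$ such that
$$\Theta(p,20\rho)-\Theta(p,\rho/\Lambda)\geq\eta\quad\text{whenever }\Lambda\eps\leq\rho\leq r/20\,.$$
Assume that this fails for some $\rho$. Then $\bw(p,2\rho)\leq C\eta$ by \eqref{mono2}. Let $\bar a$ be the average of $\Pi(u)$ on $D_\rho(p)$, and let $\chi$ be a cut-off function supported in $D_\rho(p)$, equal to $1$ in $D_{\rho/2}(p)$, with $|\nabla\chi|\leq C/\rho$. We write
$$u-\bar a=f+g+(1-\chi)(u-\bar a)\,,\qquad f:=\chi(\Pi(u)-\bar a)\,,\quad g:=\chi(u-\Pi(u))\,.$$
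By \eqref{Pi} and the Poincar\'e inequality, $\|\nabla f\|_{L^1}\leq C\eta\rho^{n-1}$. For $x\in D_\rho(p)$, \eqref{Pi} and \eqref{mono2} give
$$\int\frac{|\nabla f(y)|}{|x-y|^{n-1}}\,\de y\leq C+C\int_0^{4\rho}\bw(x,t)\,\frac{\de t}{t}\leq C+C\Theta(x,8\rho)\leq C+C\Theta(p,20\rho)\,.$$
Also $\|g\|^2_{L^2}\leq C\eta\eps\rho^{n-1}$, and $\|\nabla g\|_{L^2}^2\leq C\rho^{n-1}/\eps$ by \eqref{rellich}. We infer from \eqref{planch1} that
$$\int_{\R^{n+1}_+}|\nabla f^\e|^2+|\nabla g^\e|^2\,\de\mathbf{x}\leq C\sqrt\eta\,\rho^{n-1}\big(1+\Theta(p,20\rho)\big)\,.$$
By \eqref{far}, the extension of $(1-\chi)(u-\bar a)$ has gradient at most $C/\rho$ in $B_{\rho/4}(p)$. Since $\Theta(p,20\rho)\leq\Theta(p,\rho/\Lambda)+1$, we obtain
$$\Theta(p,\rho/\Lambda)\leq C\Lambda^{n-1}\sqrt\eta\,\big(1+\Theta(p,\rho/\Lambda)\big)+C\Lambda^{-2}\,.$$
For $\Lambda$ large and then $\eta$ small, this contradicts $\Theta(p,\rho/\Lambda)\geq c_0$.
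\end{proof}

\begin{proposition}\label{pot}
Let $r\geq2\eps$, $D_{20r}(x_0)\subset\Om$ and $M\geq1$. If $\bE(B_{12r}(x_0))\leq Mr^{n-1}\log(r/\eps)$, then $\bw(x_0,r)\leq CM^2$.
\end{proposition}

\begin{proof}
Set $\rho:=\sqrt{r\eps}$. At points of $D_r(x_0)$ whose distance to $\cT$ is at least $\rho$, Lemma \ref{decay} gives $W(u)\leq C\eps/r$. These points contribute at most $C$ to $\bw(x_0,r)$.

For $p\in\cT\cap D_{2r}(x_0)$, we have by \eqref{mono2}
$$\int_\rho^r\bw(p,5t)\,\frac{\de t}t\leq C\Theta(p,10r)\leq CM\log(r/\eps)=2CM\log(r/\rho)\,.$$
Hence $\bw(p,5t_p)\leq CM$ for some $t_p\in[\rho,r]$. By Vitali's lemma, there are disjoint discs $D_{t_i}(p_i)$ in this family such that the discs $D_{5t_i}(p_i)$ cover all the discs $D_{t_p}(p)$, and thus the remaining part of $D_r(x_0)$. Proposition \ref{clear} gives $\sum_it_i^{n-1}\log(r/\eps)\leq C\,\bE(B_{3r}(x_0))$. Therefore $\sum_it_i^{n-1}\leq CMr^{n-1}$, and the conclusion follows.
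\end{proof}

Combining the two propositions with \eqref{mono2} and Lemma \ref{heights}, we obtain uniform bounds at all scales larger than a power of $\eps$.

\begin{corollary}\label{unif}
Let $K\subset\Om$ be compact, $r_0\in(0,1]$ and $\tau\in(0,1)$. Assume that $\overline D_{100r_0}(x)\subset\Om$ and $\Theta(x,100r_0)\leq M\lambda$ for all $x\in K$. If $\eps$ is small enough, then for $x\in K$, $\eps^{1-\tau}\leq r\leq r_0$ and $z>0$,
\begin{gather*}
\bE(B_{50r}(x))\leq C\lambda r^{n-1}\,,\\
\int_{D_r(x)}\frac{W(u)}\eps+\eps|\nabla u|^2+(\eps+z)|\nabla v(y,z)|^2\,\de y\leq Cr^{n-1}\,,
\end{gather*}
and every $r$-separated subset of $\cT\cap K$ has at most $Cr^{1-n}$ points. Here $C$ also depends on $K$, $r_0$, $M$ and $\tau$.
\end{corollary}

\section{Asymptotics for the critical Allen-Cahn system}\label{secasymp}

We write $v_k$, $\bE_k$ and $\cT_k$ for the objects associated with $u_k$.

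\begin{lemma}\label{support}
Let $u_k$ solve \eqref{eq} with $\eps_k\to0$, and assume that $\lambda_k^{-1}\bE_k\rightharpoonup\mu$ as Radon measures on $\Om\times[0,\infty)$. Then $\mu$ is carried by $\Om$, and $\cT_k$ converges locally uniformly in $\Om$ to ${\rm spt}\,\mu$. Moreover $\mu(D_r(x))\geq cr^{n-1}$ whenever $x\in{\rm spt}\,\mu$ and $D_{2r}(x)\subset\Om$.
\end{lemma}

\begin{proof}
By \eqref{far}, the measures $\bE_k$ are locally bounded in $\{z>0\}$. If $x\in\Om$ is the limit of points of $\cT_k$ along a subsequence, Proposition \ref{clear} gives $\mu(\overline D_{r/2}(x))\geq cr^{n-1}$ whenever $D_{2r}(x)\subset\Om$. Conversely, if $D_{2r}(x)\subset\Om\setminus\cT_k$ along a subsequence, then $\bE_k(D_r(x)\times[0,\infty))$ stays bounded along it by Lemma \ref{decay}, so that $\mu(D_r(x))=0$. These two facts imply the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
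{\it Step 1.} Let $\phi\in C_c^\infty(\Om)$, and let $\xi\in C^\infty_c([0,\infty))$ be equal to $1$ near $0$. Green's formula, and the identity $|y-y'|^2=2y\cdot(y-y')-(|y|^2-|y'|^2)$, give
\begin{align*}
\int\phi\,\xi\,|\nabla v_k|^2\,\de\mathbf{x}&=\int\phi\,u_k\cdot(-\Delta)^{1/2}u_k\,\de x+\frac12\int|v_k|^2\Delta(\phi\,\xi)\,\de\mathbf{x}\,,\\
\frac{\gamma_n}2\iint\phi(x)\frac{|u_k(x)-u_k(y)|^2}{|x-y|^{n+1}}\,\de x\,\de y&=\int\phi\,u_k\cdot(-\Delta)^{1/2}u_k\,\de x-\frac12\int|u_k|^2(-\Delta)^{1/2}\phi\,\de x\,.
\end{align*}
The last term on each line is bounded. Since $\mu_k(\Om)\leq C$ by \eqref{bounds}, the measures $\mu_k$ and $\lambda_k^{-1}\bE_k$ converge along a subsequence to the same limit $\mu$. Let $\Sigma:={\rm spt}\,\mu$. Item (ii) follows from Lemma \ref{support}, since $\varrho$ can be any sufficiently small number. Item (iv) follows from Corollary \ref{unif}. Item (iii) follows from Lemma \ref{decay} after a further extraction. The lower density bound shows that $\Sigma$ has locally finite $\cH^{n-1}$-measure. As the boundaries of the sets $\{u_*=\ba_j\}$ in $\Om$ lie in $\Sigma$, we have $u_*\in BV_{\rm loc}(\Om;\cZ)$, see \cite[Proposition 3.62]{AFP}.

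\smallskip
\noindent{\it Step 2.} By (iv), $\lambda_k^{-1}|\nabla v_k|^2\,\de\mathbf{x}\rightharpoonup2\mu$. Taking $\mathbf{X}=(0,z\phi\,\xi)$ in \eqref{stat}, we find that $\lambda_k^{-1}|\partial_zv_k|^2\,\de\mathbf{x}\rightharpoonup\mu$. Hence, along a subsequence,
$$\lambda_k^{-1}(\partial_iv_k\cdot\partial_jv_k)_{1\leq i,j\leq n}\,\de\mathbf{x}\rightharpoonup Q\,\mu\,,$$
where $Q(x)$ is a nonnegative symmetric matrix of trace one. Taking now $\mathbf{X}=(\xi X,0)$ with $X\in C^1_c(\Om;\R^n)$, we obtain $\int(I-Q):DX\,\de\mu=0$. Write $Q=\sum_iq_i\,\nu_i\otimes\nu_i$ with a measurable orthonormal frame. The last identity says that the $(n-1)$-varifold $\mu\otimes\sum_iq_i\delta_{\nu_i^\perp}$ is stationary. Its density is bounded from below on $\Sigma$, so it is rectifiable by Allard's theorem \cite{All}, \cite[Theorem 42.4]{Sim}. This proves (i). It also shows that
\begin{equation}\label{Qnu}
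Q=\nu\otimes\nu\quad\mu\text{-a.e.},
\end{equation}
where $\nu$ is a unit normal to $\Sigma$.
\end{proof}

\section{Flat sequences and their slices}\label{secflat}

From now on we write $x=(x',t)\in\R^{n-1}\times\R$ and $\zeta=t+iz$. The gradients in $x'$ and in $(t,z)$ are denoted by $\nabla'$ and $\nabla_\zeta$. We set $\Hp:=\{z\geq0\}\subset\mathbb{C}$ and $\Hp_r:=\Hp\cap\{|\zeta|\leq r\}$. The {\sl slice} of the energy at $x'$ is the measure on $\Hp$ given by
$$\bE^{x'}:=\tfrac12|\nabla v(x',\cdot)|^2\,\de t\,\de z+\eps^{-1}W(u(x',\cdot))\,\de t\,.$$

\subsection{Blow-up and constancy of the sliced energy}

\begin{definition}\label{defflat}
A sequence of solutions $u_k$ in discs $D_{R_k}$, with $\eps_k\to0$ and $R_k\to\infty$, is {\sl flat}, with density $\theta>0$ and phases $\ba^\pm\in\cZ$, if
\begin{itemize}[leftmargin=25pt]
\item $\lambda_k^{-1}\bE_k\rightharpoonup\theta\,\cH^{n-1}\res\{t=z=0\}$;
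\item $\int_{B_R^+}|\nabla'v_k|^2\,\de\mathbf{x}=o(\lambda_k)$ for every $R>0$, where $B_R^+:=B_R\cap\R^{n+1}_+$;
\item $u_k\to\ba^\pm$ locally uniformly in $\{\pm t>0\}$.
\end{itemize}
\end{definition}

Flatness is preserved by a fixed dilation. In Theorem \ref{main1}, at $\cH^{n-1}$-a.e. $x_0\in\Sigma$ the measure $\mu$ has a tangent plane, $Q$ is approximately continuous with respect to $\mu$, and $u_*$ has traces. Rotate so that $\nu(x_0)=e_n$. If $\rho_k\to0$ slowly enough, then $|\log(\eps_k/\rho_k)|/\lambda_k\to1$. By \eqref{Qnu}, Lemmas \ref{decay} and \ref{support}, and a diagonal argument, the sequence $u_k(x_0+\rho_k\,\cdot)$ is then flat, with density $\theta(x_0)$ and phases $u_*^\pm(x_0)$. {\sl It is thus enough to prove Theorem \ref{main2} for the density and the phases of a flat sequence.}

The next lemma rests on the strong constancy argument of Allard \cite{All86}.

\begin{lemma}\label{constancy}
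Let $u_k$ be solutions in $D_{20}$ with $\eps_k\to0$, $\bE_k(B_{20})\leq M\lambda_k$ and $\int_{B_{20}^+}|\nabla'v_k|^2=o(\lambda_k)$. Along a subsequence, there are finitely many $t_i\in(-10,10)$ and $\theta_i\geq c$ such that, for every continuous $\psi$ with compact support in $\Hp\cap\{|\zeta|<10\}$,
$$\frac1{\lambda_k}\int\psi\,\de\bE_k^{x'}\to\sum_i\theta_i\,\psi(t_i)\quad\text{in }L^1_{\rm loc}(D'_{10})\,.$$
Moreover, in $D'_{10}\times(-10,10)$ the sets $\cT_k$ converge locally uniformly to $\bigcup_i\{t=t_i\}$.
\end{lemma}

\begin{proof}
We may assume that $\lambda_k^{-1}\bE_k\rightharpoonup\mu$, and that $\psi$ is smooth and nonnegative. Set $g_k(x'):=\lambda_k^{-1}\int\psi\,\de\bE_k^{x'}$. We use \eqref{stat} with $\mathbf{X}=(\psi(\zeta)Y(x'),0,0)$. Apart from $\lambda_k\int g_k\,\dv Y$, every term contains a factor $\nabla'v_k$. By the Cauchy-Schwarz inequality,
$$\nabla g_k=\dv G_k+f_k\quad\text{with }G_k,f_k\to0\text{ in }L^1(D'_{10})\,.$$
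Hence the distributional limit of $g_k$ is a constant. For a cut-off function $\phi$, we have $\nabla(\phi g_k)=\dv(\phi G_k)+\tilde f_k$ with $\tilde f_k$ bounded in $L^1$, and therefore
$$\phi g_k=(1-\Delta)^{-1}\big(\phi g_k-\dv\tilde f_k\big)-(1-\Delta)^{-1}\dv\,\dv(\phi G_k)\,.$$
The first term is precompact in $L^1_{\rm loc}$. The second one tends to zero in distributions, and also in measure by the weak type Calder\'on-Zygmund estimate. So $g_k$ converges locally in measure to its distributional limit. Since $g_k\geq0$, Scheff\'e's lemma gives convergence in $L^1_{\rm loc}$.

It follows that, in $D'_{10}\times(-10,10)$, the measure $\mu$ is the product of $\de x'$ with a finite measure in $t$. By Lemma \ref{support}, each point of the support of the latter is an atom of mass at least $c$, and $\cT_k$ converges to ${\rm spt}\,\mu$.
\end{proof}

Until the end of Section \ref{secquant} we fix a flat sequence, and we drop the index $k$. Constants may depend on $\theta$, and $o(1)$ refers to $k\to\infty$. Corollary \ref{unif} applies in every fixed disc with $r_0=1$. By Lemma \ref{constancy},
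\begin{equation}\label{L1}
\lambda^{-1}\bE^{x'}(\Hp_1)\to\theta\quad\text{in }L^1(D_3')\,.
\end{equation}
We choose $\delta_k\to0$ so slowly that $\int_{B_{100}^+}|\nabla'v|^2\leq\delta_k^2\lambda$. A disc $D_r(p)$ with $p\in\cT\cap D_2$ and $r\leq1$ is called {\sl horizontal} if
$$\int_{B_{20r}(p)\cap\R^{n+1}_+}|\nabla'v|^2\,\de\mathbf{x}\leq\delta_k\lambda r^{n-1}\,.$$
If the centers are $r$-separated, at most $C\delta_kr^{1-n}$ discs of radius $r$ are not horizontal. We also introduce a sliced version of $\Theta$, namely
$$\bar\Theta((x',t),r):=\int\bar\varphi\Big(\frac{|\zeta-t|}{r}\Big)\de\bE^{x'}(\zeta)\,,\qquad\bar\varphi(\rho):=\int_{\R^{n-1}}\varphi\big(\sqrt{|y'|^2+\rho^2}\big)\,\de y'\,.$$
The function $\bar\varphi$ is Lipschitz and nonincreasing, it vanishes on $[1,\infty)$, and $\bar\varphi(0)=1$.

\begin{corollary}\label{horizontal}
Let $\tau\in(0,1)$. There is a sequence $\eta_k\to0$, with $\eta_k\geq1/\lambda$, such that the following holds for $k$ large and every horizontal disc $D_r(p)$ with $r\geq\eps^{1-\tau}$.
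\begin{itemize}[leftmargin=25pt]
\item[\rm (i)] $\displaystyle\int_{D'_r(p')}\sup_{|t-p_n|\leq r}|\Theta-\bar\Theta|((x',t),r)\,\de x'\leq\eta_k\lambda r^{n-1}$.
\item[\rm (ii)] There is a set $A_p\subset D'_{3r}(p')$ with $|A_p|\leq\eta_kr^{n-1}$ such that, for all $x'\in D'_{3r}(p')\setminus A_p$ and all $q\in\cT\cap D_r(p)$,
$$\bE^{x'}\big(\{|\zeta-q_n|<\eta_kr\}\big)\geq c\tau\lambda\,.$$
\end{itemize}
\end{corollary}

\begin{proof}
It is enough to prove this for $k$ large with a fixed $\eta>0$ in place of $\eta_k$. If it fails for some discs $D_{r_k}(p_k)$, we apply Lemma \ref{constancy} to $u_k(p_k+r_k\,\cdot)$. This is possible by Corollary \ref{unif}, because $\lambda':=\log(r_k/\eps_k)$ lies between $\tau\lambda$ and $\lambda$. In the rescaled variables, $\Theta((x',t),1)/\lambda'$ converges to $\sum_i\theta_i\bar\varphi(|t-t_i|)$, uniformly for $|x'|,|t|\leq1$. For each $t$, the quantity $\bar\Theta((x',t),1)/\lambda'$ has the same limit in $L^1(D_1')$, and its Lipschitz constant in $t$ is bounded in $L^1(D_1')$. This gives (i). For $k$ large, every $q\in\cT\cap D_1$ satisfies $|q_n-t_i|<\eta/2$ for some $i$. Moreover $\bE^{x'}(\{|\zeta-t_i|<\eta/2\})\geq\theta_i\lambda'/2$ outside a subset of $D_3'$ whose measure tends to zero. This gives (ii), and a contradiction.
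\end{proof}

\subsection{Good slices}
Fix an even cut-off function $\chi_0\in C_c^\infty(-5,5)$ with $0\leq\chi_0\leq1$ and $\chi_0=1$ on $[-4,4]$, and set $\chi(x):=\chi_0(|x'|)\chi_0(t)$. Let $\tilde v(x',\cdot)$ be the harmonic extension to the half-plane $\Hp$ of the function of one variable $(\chi u)(x',\cdot)$.

\begin{lemma}\label{fourier}
For $0<\ell\leq2$,
$$\int_{D_3'}\int_{\Hp_2\cap\{z<\ell\}}|\nabla_\zeta(v-\tilde v)|^2\leq C\int_{D_{10}\times(0,\ell)}|\nabla'v|^2+C\ell\log^2(2+1/\ell)\,.$$
\end{lemma}

\begin{proof}
Let $\hat v:=(\chi u)^\e$. We have
$$(\nabla\hat v-\chi\nabla v)(x,z)=\int\nabla\mathbf{P}(x-y,z)\big(\chi(y)-\chi(x)\big)u(y)\,\de y\,,$$
which is bounded by $C(1+|x|)^{-n-1}\log(2+1/z)$ for $z\leq2$. It thus suffices to show that
$$\int_{\{z<\ell\}}|\nabla_\zeta(\hat v-\tilde v)|^2\leq C\int_{\{z<\ell\}}|\nabla'\hat v|^2\,.$$
Both sides are quadratic forms in $\chi u$ given by Fourier multipliers. With $a=|\xi|$ and $a'=|\xi_n|$, the multiplier on the left is
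$$\int_0^\ell (a')^2(e^{-az}-e^{-a'z})^2+(ae^{-az}-a'e^{-a'z})^2\,\de z\,.$$
The integrand is at most $2(a-a')^2$, and its integral over $(0,\infty)$ equals $(a-a')^2/(2a)$. Since $(a-a')^2\leq|\xi'|^2$, the multiplier is at most $2|\xi'|^2\min(\ell,1/a)$. The multiplier on the right is $|\xi'|^2(1-e^{-2a\ell})/(2a)\geq c|\xi'|^2\min(\ell,1/a)$.
\end{proof}

Given $N\geq2$, let $\cS$ be the set of all $x'\in D_3'$ such that
\begin{gather}
\int_{-5}^5\frac{W(u)}{\eps}+\eps|\partial_tu|^2\,\de t\leq N\,,\label{s1}\\
\int_{\Hp_2}|\nabla'v|^2+|\nabla_\zeta(v-\tilde v)|^2\,\de t\,\de z+\big|\bE^{x'}(\Hp_1)-\theta\lambda\big|\leq\delta_k\lambda\,.\label{s2}
\end{gather}
We call them {\sl good slices}. By Corollary \ref{unif}, Lemma \ref{fourier} and \eqref{L1}, if $\delta_k\to0$ slowly enough then
\begin{equation}\label{badslices}
|D_3'\setminus\cS|\leq C/N+o(1)\,.
\end{equation}
Let $\cT^{x'}:=\{t\in[-5,5]:(x',t)\in\cT\}$. By Lemma \ref{support}, these sets lie in an interval $[-o(1),o(1)]$ independent of $x'\in D_3'$.

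\begin{lemma}\label{slice}
Let $x'\in\cS$ and let $k$ be large.
\begin{itemize}[leftmargin=25pt]
\item[\rm (i)] The set $\cT^{x'}$ is covered by at most $CN$ intervals of length $\eps$. The function $J:=\partial_t(\Pi(u))(x',\cdot)$ on $[-5,5]$ is supported in $\cT^{x'}$, and $\|J\|_{L^1}\leq CN$.
\item[\rm (ii)] In $\Hp_2$ we have
$$\partial_t\tilde v-i\partial_z\tilde v=\frac i\pi\int\frac{J(s)}{\zeta-s}\,\de s+\mathcal{R}(\zeta)\,,\qquad\int|\mathcal{R}(t+iz)|^2\,\de t\leq CN\Big(1+\frac{\eps}{(\eps+z)^2}\Big)\,.$$
\item[\rm (iii)] If $|t_0|\leq1$, $\rho\leq1$ and $\dist(t_0,\cT^{x'})\geq2\rho$, then $\bE^{x'}(\{|\zeta-t_0|<\rho\})\leq CN^2+C\delta_k\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Item (i) follows from \eqref{lip}, \eqref{Pi} and \eqref{s1}. For a compactly supported Lipschitz function $f$ of one variable, $\partial_tf^\e-i\partial_zf^\e=\frac i\pi\int f'(s)(\zeta-s)^{-1}\de s$. We apply this to $f=\chi\Pi(u)$. Its derivative is $J$ plus a bounded function supported in $\{4\leq|t|\leq5\}$. The remaining part $g=\chi(u-\Pi(u))$ satisfies $\|g\|_{L^2}^2\leq CN\eps$ and $\|g'\|_{L^2}^2\leq CN/\eps$, so (ii) follows from \eqref{planch2}. In the situation of (iii), the Cauchy integral in (ii) is at most $CN/\rho$ on the half-disc, and we conclude with \eqref{s1} and \eqref{s2}.
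\end{proof}

Let $\rho\geq\eps$ and $\rho'\geq2\rho$. We say that a good slice has the {\sl gap} $[\rho,\rho']$ if no two points of $\cT^{x'}$ are at a distance belonging to $[\rho,\rho']$. In this case $\cT^{x'}$ splits into at most $CN$ {\sl clusters}, of diameter less than $\rho$ and at mutual distance larger than $\rho'$. We represent each cluster by its least element. Note that by Lemma \ref{slice}(i),
\begin{equation}\label{distances}
\text{the distances between points of $\cT^{x'}$ lie in at most $CN^2$ intervals of length $2\eps$.}
\end{equation}

For $L\geq4$, let $\cS^L$ be the set of good slices having the gap $[L^{1/2}\eps,L^2\eps]$. For $x'\in\cS^L$, let $h_1<\dots<h_\kappa$ represent the clusters, and let $\bb_i$ be the integral of $J$ over the $i$-th cluster. It is the difference between the wells on the two sides of that cluster. We set
$$\bc(x'):=\sum_{i=1}^\kappa|\bb_i|^2\,.$$

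\begin{lemma}\label{upper}
Fix $N$ and $L$. For $k$ large and all $x'\in\cS^L$, the number $\bc(x')$ is the cost of a chain from $\ba^-$ to $\ba^+$. If \eqref{TI} holds, then $\bc(x')\geq2\pi\theta-o(1)$, uniformly in $x'$.
\end{lemma}

\begin{proof}
Constants in this proof depend on $N$ and $L$. Let $S:\R\to\cZ$ be the step function going from $\ba^-$ to $\ba^+$ with jumps $\bb_i$ at $h_i$, and let $f:=(\chi u)(x',\cdot)$. By \eqref{s1}, $\|f-\chi S\|^2_{L^2}\leq C\eps$ and $\|f'\|_{L^2}^2\leq C/\eps$. Writing $\Delta_hf:=f(\cdot+h)-f$, we have
$$\frac12\int_{\Hp}|\nabla_\zeta\tilde v|^2=\frac1{2\pi}\int_0^\infty\|\Delta_hf\|_{L^2}^2\,\frac{\de h}{h^2}\,.$$
The ranges $h<\eps$ and $h>1$ contribute at most $C$. For $\eps\leq h\leq1$ we have $\|\Delta_hf\|_{L^2}\leq\|\Delta_hS\|_{L^2}+C(h+\sqrt\eps)$ and $\|\Delta_hS\|_{L^2}^2\leq Ch$. Together with \eqref{s1} and \eqref{s2}, this gives
$$\theta\lambda\leq\frac1{2\pi}\int_\eps^1\|\Delta_hS\|_{L^2}^2\,\frac{\de h}{h^2}+o(\lambda)\,.$$
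Since $\theta>0$, some $\bb_i$ is not zero, which proves the first claim. Under \eqref{TI} we have $|\Delta_hS(t)|^2\leq\sum_{t<h_i\leq t+h}|\bb_i|^2$ for a.e. $t$. Hence $\|\Delta_hS\|_{L^2}^2\leq h\,\bc(x')$, and the second claim follows.
\end{proof}

\section{Quantization of the energy}\label{secquant}

For $L\geq1$ we consider the following measures on $\R^n$:
$$\bV_L:=\Big(\frac{W(u)}{\eps}+\int_0^{L\eps}|\nabla'v|^2\,\de z\Big)\de x\,,\qquad\widehat\bV_L:=\Big(\frac{W(u)}{\eps}+\int_0^{L\eps}|\nabla v|^2\,\de z\Big)\de x\,.$$
They are not divided by $\lambda$. The next two propositions hold for every potential satisfying (H1)-(H2).

\subsection{An upper bound from the monotonicity formula}

\begin{proposition}\label{virial}
For every $L\geq1$, we have $\limsup_{k\to\infty}\bV_L(D_1)\leq\theta\,\omega_{n-1}$.
\end{proposition}

\begin{proof}
We fix $\tau\in(0,1/2)$, $N\geq2$ and a large integer $K$. The constants $C$ may depend on $\tau$ and $L$, but not on $N$ or $K$. Set $r_j:=\eps^{j/K}$ and $\mathcal{J}:=\{j\in\mathbb{N}:1\leq j\leq(1-\tau)K-2\}$. For $j\in\mathcal{J}$, let $\cS_j$ be the set of good slices having the gap $[r_{j+2},r_{j-1}]$. By \eqref{distances}, a good slice fails to belong to $\cS_j$ for at most $CN^2$ indices $j$. With \eqref{badslices}, this gives
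\begin{equation}\label{windows}
\frac1K\sum_{j\in\mathcal{J}}|D_3'\setminus\cS_j|\leq\frac CN+\frac{CN^2}{K}+o(1)\,.
\end{equation}
For $x'\in\cS_j$, let $H_j(x')$ be the set of representatives of the clusters for this gap. We shall average the monotonicity formula over centers distributed according to the measure
$$\mathfrak{m}_j:=\int_{\cS_j\cap D'_{1+\tau}}\ \sum_{h\in H_j(x')}\delta_{(x',h)}\,\de x'\,,$$
which is carried by $\cT\cap D_2$. For $r\in[r_{j+1},r_j]$, we denote by $\mathcal{N}_r$ a maximal $r$-separated subset of $\cT\cap D_2$. By Corollary \ref{unif}, it has at most $Cr^{1-n}$ points.

\smallskip
\noindent{\it Step 1.} We claim that
\begin{equation}\label{step1}
\sum_{j\in\mathcal{J}}\int\big(\Theta(x,r_j)-\Theta(x,r_{j+1})\big)\,\de\mathfrak{m}_j(x)\leq\big(\theta|D'_{1+\tau}|+o(1)\big)\lambda\,.
\end{equation}
Let $r\in\{r_j,r_{j+1}\}$ and $p\in\mathcal{N}_r$. A vertical segment of length $2r$ contains at most one point of $H_j(x')$. Hence $\int_{D_r(p)}|\Theta-\bar\Theta|(x,r)\,\de\mathfrak{m}_j$ is at most $\eta_k\lambda r^{n-1}$ if $D_r(p)$ is horizontal, by Corollary \ref{horizontal}(i). In any case it is at most $C\lambda r^{n-1}$, by Corollary \ref{unif}. Since only $C\delta_kr^{1-n}$ discs are not horizontal, we may replace $\Theta$ by $\bar\Theta$ in \eqref{step1}.

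Let $x'\in\cS_j$ and $d(\zeta):=\dist(\zeta,\cT^{x'})$. At most one cluster is within distance $2r$ of a given $\zeta$, so that
$$\sum_{h\in H_j(x')}\bar\varphi\Big(\frac{|\zeta-h|}{r}\Big)=\bar\varphi\Big(\frac{d(\zeta)}{r}\Big)+O\Big(\frac{r_{j+2}}{r_{j+1}}\Big)\mathbf{1}_{\Hp_1}(\zeta)\,.$$
The functions $\bar\varphi(d/r_j)-\bar\varphi(d/r_{j+1})$ are nonnegative, and their sum over $j$ is at most $\mathbf{1}_{\Hp_1}$. The total contribution of a good slice is therefore at most $(1+o(1))\bE^{x'}(\Hp_1)$, and \eqref{step1} follows from \eqref{s2}.

\smallskip
\noindent{\it Step 2.} We claim that, uniformly for $r\in[r_{j+1},r_j]$,
\begin{equation}\label{step2}
\int r\partial_r\Theta(x,r)\,\de\mathfrak{m}_j(x)\geq\bV_L(D_1)-C|D_3'\setminus\cS_j|-o(1)\,.
\end{equation}
By \eqref{mono} and Fubini's theorem, the left hand side equals
$$\int\mathcal{A}(y)\frac{W(u)}\eps\,\de y+\int\mathcal{B}(\mathbf{y})[\nabla v,\nabla v]\,\de\mathbf{y}\,,$$
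where the function $\mathcal{A}$ and the matrix field $\mathcal{B}$ are nonnegative and given by
$$\mathcal{A}(y):=\frac1{r^{n-1}}\int\varphi\Big(\frac{|y-x|}r\Big)\de\mathfrak{m}_j(x)\,,\qquad\mathcal{B}(\mathbf{y}):=\frac1{r^{n-1}}\int\Psi\Big(\frac{\mathbf{y}-x}r\Big)\de\mathfrak{m}_j(x)\,.$$
An integration by parts shows that $\int_{\R^{n-1}}\Psi(y',0,0)\,\de y'=I'$, the orthogonal projection of $\R^{n+1}$ onto the $x'$-directions.

Let $y\in D_1$ satisfy $|y-q|<\eta_kr$ for some $q\in\cT$, and let $0<z<L\eps$. Choose $p\in\mathcal{N}_r$ with $q\in D_r(p)$, and suppose that $D_r(p)$ is horizontal. Consider $x'\in D_r'(y')\cap\cS_j\setminus A_p$. By Corollary \ref{horizontal}(ii) and Lemma \ref{slice}(iii), the set $\cT^{x'}$ has a point within distance $2\eta_kr$ of $q_n$, once $k$ is large. Hence $H_j(x')$ has a point within distance $3\eta_kr+r_{j+2}=o(r)$ of $y_n$. We keep only this point on each such slice. Since $D'_r(y')\subset D'_{1+\tau}\cap D'_{3r}(p')$ and $z=o(r)$, we obtain
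$$\mathcal{A}(y)\geq1-C\kappa_p-o(1)\,,\qquad\mathcal{B}(y,z)\geq I'-(C\kappa_p+o(1))I\,,$$
where $\kappa_p:=r^{1-n}|D'_{3r}(p')\setminus(A_p\cup\cS_j)|$. For all other points we use only that $\mathcal{A}$ and $\mathcal{B}$ are nonnegative. Now $\widehat\bV_L(D_{2r}(p))\leq Cr^{n-1}$ by Corollary \ref{unif}, and the discs which are not horizontal contribute $O(\delta_k)$. The left hand side of \eqref{step2} is thus at least
$$\bV_L(D_1)-\widehat\bV_L\big(D_1\cap\{\dist(\cdot,\cT)\geq\eta_kr\}\big)-C\sum_{p}\kappa_pr^{n-1}-o(1)\,,$$
the sum being taken over the horizontal discs.

By Lemma \ref{decay}, the density of $\widehat\bV_L$ at distance $\rho\geq\eps$ from $\cT$ is at most $C\eps/\rho^2$. By Corollary \ref{unif}, $|D_1\cap\{\dist(\cdot,\cT)\leq\rho\}|\leq C\rho$ for $\rho\geq r$. So the second term is at most $C\eps/(\eta_k^2r)\leq C\eps^\tau\lambda^2=o(1)$. For the third term, we use Corollary \ref{horizontal}(ii) with $q=p$, the bounded overlap of the sets $D'_{3r}(p')\times\{|\zeta-p_n|<r\}$, and \eqref{L1}:
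$$c\tau\lambda\sum_p\kappa_pr^{n-1}\leq C\int_{D_3'\setminus\cS_j}\bE^{x'}(\Hp_1)\,\de x'\leq C\lambda\big(|D_3'\setminus\cS_j|+o(1)\big)\,.$$
This proves \eqref{step2}.

\smallskip
\noindent{\it Step 3.} We integrate \eqref{step2} with respect to $\de r/r$ over $[r_{j+1},r_j]$, which has measure $\lambda/K$, and we sum over $j$. By \eqref{step1} and \eqref{windows},
$$\frac{\#\mathcal{J}}{K}\,\limsup_{k\to\infty}\bV_L(D_1)\leq\theta|D'_{1+\tau}|+\frac CN+\frac{CN^2}K\,.$$
We let $K\to\infty$, then $N\to\infty$, and finally $\tau\to0$.
\end{proof}

\subsection{A lower bound from the Hopf differential}

\begin{proposition}\label{hopf}
Given $N\geq2$ and $\eta>0$, there exist $L\geq4$ and a subsequence along which
$$|\cS\setminus\cS^L|\leq\eta\quad\text{and}\quad\int_{\cS^L\cap D'_{1-1/N}}\bc(x')\,\de x'\leq2\pi\theta\,\omega_{n-1}+\eta\,.$$
\end{proposition}

\begin{proof}
{\it Step 1. Choice of the scales.} Fix $\delta\in(0,1/2)$. For an integer $j\geq2$, set $L=2^j$ and $\ell=L\eps$. Along a diagonal subsequence, the limits
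$$e_j:=\lim_{k\to\infty}\int_{D_3'}\int_{\Hp_2\cap\{\delta\ell/2<z<2\ell\}}|\nabla'v|^2+|\nabla_\zeta(v-\tilde v)|^2\,,\qquad\beta_j:=\lim_{k\to\infty}|\cS\setminus\cS^L|$$
exist for all $j$. The bound in Proposition \ref{virial} does not depend on $L$. Applying it to the flat sequence $u_k(10\,\cdot)$ and using Lemma \ref{fourier}, we find that $\sum_je_j<\infty$. If an interval $[A\eps,(A+2)\eps]$ meets $[2^{j/2}\eps,2^{2j}\eps]$, then $\frac12\log_2A\leq j\leq2\log_2(A+2)$. The sum of $1/j$ over these indices is bounded independently of $A$. Hence $\sum_j\beta_j/j\leq CN^2$ by \eqref{distances}. Since the harmonic series diverges, there is a sequence of indices $j\to\infty$ along which
$$j\,e_j+\beta_j\to0\,.$$
We set $\Lambda:=\sqrt j\,(je_j+1/j)^{-1/4}$, so that $\sqrt j/\Lambda\to0$ and $\Lambda\sqrt{e_j}\to0$. Below, $o_j(1)$ denotes a quantity which vanishes when first $k\to\infty$ and then $j\to\infty$ along this sequence, with $N$ and $\delta$ fixed.

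\smallskip
\noindent{\it Step 2. The Pohozaev inequality.} Let $F\in C_c^\infty(-1,1)$ be real valued, with $F(t)=t$ near $0$ and $F'\leq1$. Let $\xi\in C_c^\infty([0,1);[0,1])$ be equal to $1$ on $[0,1/2]$, and set
$$f_0(\zeta):=\big(F(t)+izF'(t)\big)\xi(z)\,.$$
We identify complex functions with vector fields in the $(t,z)$-plane, and write $\bar\partial=\frac12(\partial_t+i\partial_z)$. The function $f_0$ is real on $\{z=0\}$. Moreover $|\bar\partial f_0|\leq Cz$, $\bar\partial f_0=0$ near the origin, and $\frac12\dv_\zeta f_0=F'\leq1$ for $z\leq1/2$. We define
$$f(x',\zeta):=\sum_i\ell\,f_0\Big(\frac{\zeta-h_i(x')}{\ell}\Big)\quad\text{if }x'\in\cS^L\cap D'_{1-1/N}\,,$$
and $f(x',\cdot):=0$ otherwise. The terms of the sum have disjoint supports. For a function $g$, let $g^\sharp$ be its convolution in $x'$ with a nonnegative even mollifier at scale $\Lambda\ell$. For $k$ large, $f^\sharp$ is supported in $D_1\times[0,\ell]$, and $|\nabla'f^\sharp|\leq C/\Lambda$.

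The Hopf differential of the slices is
$$\Phi:=(\partial_tv-i\partial_zv)\cdot(\partial_tv-i\partial_zv)=|\partial_tv|^2-|\partial_zv|^2-2i\,\partial_tv\cdot\partial_zv\,.$$
With $\mathbf{X}=(0,{\rm Re}f^\sharp,{\rm Im}f^\sharp)$, identity \eqref{stat} reads
\begin{multline*}
\int{\rm Re}\big(\Phi\,\bar\partial f^\sharp\big)\,\de\mathbf{x}=\frac1\eps\int W(u)\,\partial_tf^\sharp\,\de x+\frac12\int|\nabla'v|^2\,\dv_\zeta f^\sharp\,\de\mathbf{x}\\
-\sum_{l<n}\int\partial_lv\cdot\big({\rm Re}(\partial_lf^\sharp)\,\partial_tv+{\rm Im}(\partial_lf^\sharp)\,\partial_zv\big)\,\de\mathbf{x}\,.
\end{multline*}
The first two terms on the right add up to at most $\bV_L(D_1)+Ce_j+o(1)$. By Corollary \ref{unif},
\begin{equation}\label{perheight}
\int_{D_2}|\nabla v(x,z)|^2\,\de x\leq\frac{C}{\eps+z}\,.
\end{equation}
Thus $\int_{D_1\times(0,\ell)}|\nabla v|^2\leq Cj$, and the last term is bounded by $C\sqrt{j\,\bV_L(D_1)}/\Lambda$. We conclude from Proposition \ref{virial} that
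\begin{equation}\label{poho}
\int{\rm Re}\big(\Phi^\sharp\,\bar\partial f\big)\,\de\mathbf{x}=\int{\rm Re}\big(\Phi\,\bar\partial f^\sharp\big)\,\de\mathbf{x}\leq\theta\,\omega_{n-1}+o_j(1)\,.
\end{equation}

\smallskip
\noindent{\it Step 3. Evaluation of the left hand side.} Since $|\bar\partial f|\leq Cz/\ell$, the heights $z<\delta\ell$ contribute at most $C\delta$, by \eqref{perheight}. Let $G:=D_2\times(\delta\ell,\ell)$. By \eqref{perheight}, $\|\nabla v\|_{L^2(G)}\leq C_\delta$. Interior estimates for the harmonic map $\nabla'v$ give $\ell\|\nabla\nabla'v\|_{L^2(G)}\leq C_\delta\sqrt{e_j}+o(1)$. Hence
$$\int_G|\Phi^\sharp-\Phi||\bar\partial f|\leq C\Lambda\ell\int_G|\nabla v||\nabla\nabla'v|=o_j(1)\,.$$

Now fix $x'\in\cS^L$, and consider the rectangle $G_i:=\{|t-h_i|<\ell,\ \delta\ell<z<\ell\}$. The $i$-th cluster has diameter less than $\ell/\sqrt L$, and the other ones are at distance at least $L\ell/2$ from $G_i$. Therefore, in $G_i$,
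$$\Big|\int\frac{J(s)}{\zeta-s}\,\de s-\frac{\bb_i}{\zeta-h_i}\Big|\leq\frac{C_{N,\delta}}{\ell\sqrt L}\,.$$
By Lemma \ref{slice}(ii) and the definition of $e_j$, it follows that
$$\int_{\cS^L}\sum_i\int_{G_i}\Big|\partial_tv-i\partial_zv-\frac{i\,\bb_i}{\pi(\zeta-h_i)}\Big|^2\leq Ce_j+\frac{C_{N,\delta}}{L}+o(1)=o_j(1)\,.$$
By the Cauchy-Schwarz inequality, we may thus replace $\Phi$ in $G_i$ by $-|\bb_i|^2\pi^{-2}(\zeta-h_i)^{-2}$, up to a total error $o_j(1)$. As $\bar\partial f_0$ vanishes near the origin, extending the resulting integral to the heights $z<\delta\ell$ costs at most $CN\delta$.

Finally, we apply Stokes' formula to $\zeta^{-2}f_0$ outside a small half-disc centered at the origin. The real axis does not contribute to the real part, because $f_0$ is real there. We get $\int_{\Hp}{\rm Re}(\zeta^{-2}\bar\partial f_0)=-\pi/2$. Altogether,
$$\int{\rm Re}\big(\Phi^\sharp\,\bar\partial f\big)\,\de\mathbf{x}\geq\frac1{2\pi}\int_{\cS^L\cap D'_{1-1/N}}\bc(x')\,\de x'-CN\delta-o_j(1)\,.$$
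In view of \eqref{poho}, the proposition follows by choosing $\delta$ small, then $j$ large, and then $k$ large.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
As observed after Definition \ref{defflat}, it is enough to consider a flat sequence. The costs of chains from $\ba^-$ to $\ba^+$ form an unbounded and locally finite subset of $(0,\infty)$. For (i), let $\bc_*$ be its least element. For (ii), let $\bc_*$ be its least element which is not smaller than $2\pi\theta$.

Given $N$ and $\eta$, take $L$ and a subsequence from Proposition \ref{hopf}. In both cases, Lemma \ref{upper} shows that $\bc(x')\geq\bc_*$ on $\cS^L$ for $k$ large. By \eqref{badslices} and Proposition \ref{hopf},
$$\bc_*\Big(\omega_{n-1}-\frac CN-\eta\Big)\leq2\pi\theta\,\omega_{n-1}+\eta\,.$$
Letting $N\to\infty$ and $\eta\to0$, we obtain $\bc_*\leq2\pi\theta$. This is (i) in the first case. In the second case it forces $2\pi\theta=\bc_*$, which is (ii). \qed

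\section{Failure of quantization}\label{secfail}

In the example below, a symmetry constraint forces an interface to split into two layers at a distance which is a prescribed power of $\eps$.

\begin{proof}[Proof of Theorem \ref{main3}]
It is enough to treat $n=2$, since a solution in $\R^2$ extends to $\R^n$ as a function of $(x_1,x_n)$ with the same energy density. We write
$$\ba_\pm:=(\pm\alpha,0,0)\,,\qquad\bc_\pm:=(0,\pm\beta,\gamma)\,,\qquad\sigma:=|\ba_\pm-\bc_\pm|^2=\alpha^2+\beta^2+\gamma^2\,,$$
so that $\alpha^2<\sigma<2\alpha^2$. Let $\tau\in(0,1)$ be defined by $\pi\vartheta=(1-\tau)\sigma+2\tau\alpha^2$, and set $\ell:=\eps^\tau$.

\smallskip
\noindent{\it Step 1. Construction.} Let $\mathsf{R}_i$ be the reflection of $\R^3$ changing the sign of $y_i$. Both $\mathsf{R}_1$ and $\mathsf{R}_2$ preserve $W$. Let $\mathscr{X}$ be the space of maps $u\in H^{1/2}_{\rm loc}(\R^2;\R^3)$ such that
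$$u(x+\ell e_1)=\mathsf{R}_2u(x)\,,\qquad u(x+e_2)=\mathsf{R}_1u(x)\,.$$
These maps are doubly periodic, and we denote by $\langle\cdot\rangle$ the average over a period. With $\Delta_yu:=u(\cdot+y)-u$, their mean energy density is
$$\mathcal{F}(u):=\frac1{8\pi}\int_{\R^2}\langle|\Delta_yu|^2\rangle\,\frac{\de y}{|y|^3}+\frac1\eps\langle W(u)\rangle\,.$$
Choose $b$ so large that $W$ increases along rays outside the ball of radius $b$. The projection onto this ball preserves $\mathscr{X}$ and does not increase $\mathcal{F}$. Hence $\mathcal{F}$ has a minimizer $u$ in $\mathscr{X}$ with $|u|\leq b$. Averaging periodic test functions over the two symmetries, we see that $u$ solves \eqref{eq} in $\R^2$.

\smallskip
\noindent{\it Step 2. Upper bound.} Let $w:=\ell/\lambda$. We define a $\cZ$-valued map $S^0$ with the symmetries of $\mathscr{X}$ as follows. It equals $\ba_\pm$ for $w/2<\pm x_2\leq1/2$. In the strip $|x_2|<w/2$, it equals $\bc_+$ or $\bc_-$ according to the parity of $\lfloor x_1/\ell\rfloor$. Then
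$$\langle|\Delta_yS^0|^2\rangle\leq\begin{cases}2\sigma|y_2|+C|y|/\lambda&\text{if }|y|\leq w\,,\\4\alpha^2|y_2|+Cw&\text{if }w<|y|\leq1/2\,.\end{cases}$$
A mollification $u^0$ of $S^0$ at scale $\eps$ belongs to $\mathscr{X}$ and satisfies the same bounds, together with $\langle W(u^0)\rangle\leq C\eps$ and $\langle|\nabla u^0|^2\rangle\leq C/\eps$. Hence
$$\mathcal{F}(u)\leq\mathcal{F}(u^0)\leq\frac1{2\pi}\Big(2\sigma\log\frac w\eps+4\alpha^2\log\frac1w\Big)+C=(\vartheta+o(1))\lambda\,.$$

\smallskip
\noindent{\it Step 3. Lower bound.} Write $\Delta_h$ for $\Delta_{he_2}$. Expanding in Fourier series, we find
\begin{equation}\label{lowF}
\mathcal{F}(u)\geq\frac1{2\pi}\int_0^\infty\langle|\Delta_hu|^2\rangle\,\frac{\de h}{h^2}\quad\text{and}\quad\langle|\Delta_hu|^2\rangle\leq Ch\,\mathcal{F}(u)\leq Ch\lambda\,.
\end{equation}
Let $S(x)$ be the well nearest to $u(x)$ if $x\notin\cT$, and let $S:=\bc_+$ on $\cT$. Then $\langle|u-S|^2\rangle\leq C\langle W(u)\rangle\leq C\eps\lambda$. Let $Z:=\{S\in\{\bc_+,\bc_-\}\}$. Since $\mathsf{R}_2$ exchanges $\bc_+$ and $\bc_-$, a horizontal line which meets $Z$ also meets $\cT$. By \eqref{lip}, the average of $W(u)$ on this line is at least $c\eps/\ell$. Therefore $\langle\mathbf{1}_Z\rangle\leq C\ell\lambda$.

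Let $S_1$ be the first component of $S$, and $\psi(h):=\langle|\Delta_hS_1|\rangle$. The function $\psi$ is subadditive. We have $\psi(1)=2\langle|S_1|\rangle\geq2\alpha-C\ell\lambda$, and $\psi(h)\leq C(h+\eps)\lambda$ by \eqref{lowF}. Writing $1=Mh+h'$ with $M\in\mathbb{N}$ and $0\leq h'<h$, we deduce that
$$\psi(h)\geq h\big(\psi(1)-\psi(h')\big)\geq(2\alpha-o(1))h\quad\text{uniformly for }h\leq\lambda^{-2}\,.$$
For any two wells $y,y'$ we have $|y-y'|^2\geq\frac\sigma\alpha|y_1-y_1'|$. If both belong to $\{\ba_+,\ba_-\}$, then $|y-y'|^2=2\alpha|y_1-y_1'|$. Consequently,
$$\langle|\Delta_hS|^2\rangle\geq\max\Big\{\frac\sigma\alpha\psi(h)\,,\ 2\alpha\psi(h)-C\ell\lambda\Big\}\,.$$
It follows that $\langle|\Delta_hu|^2\rangle$ is at least $(2\sigma-o(1))h$ for $\eps\lambda^2\leq h\leq\lambda^{-2}$, and at least $(4\alpha^2-o(1))h$ for $\ell\lambda^2\leq h\leq\lambda^{-2}$. By \eqref{lowF}, $\mathcal{F}(u)\geq(\vartheta-o(1))\lambda$.

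\smallskip
\noindent{\it Step 4. Conclusion.} The energy density of $u$ is $\ell$-periodic in $x_1$ and $1$-periodic in $x_2$, with mean $\mathcal{F}(u)$. Hence \eqref{bounds} holds in every disc, and Theorem \ref{main1} applies along a sequence $\eps_k\to0$. The limit measure $\mu$ is invariant under horizontal translations and $1$-periodic in $x_2$. By the lower density bound, it is carried by a locally finite union of horizontal lines. By Steps 2 and 3, the densities of the lines in one period add up to $\vartheta$.

The map $u_*$ is invariant under $\mathsf{R}_2$, so it takes values in $\{\ba_+,\ba_-\}$. Every chain with both ends in this set costs at least $2\sigma$. By Theorem \ref{main2}(i), each line has density at least $\sigma/\pi$. Since $\pi\vartheta<2\alpha^2<2\sigma$, there is exactly one line in each period. After a vertical translation, $\mu=\vartheta\,\cH^1\res\{x_2\in\mathbb{Z}\}$.
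\end{proof}

\end{document}
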